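\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\viol}{\operatorname{viol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ins}[1]{\mathsf{#1}}

\title[Bundles of equilibrium states]{The bundle of equilibrium states for a translation invariant finite range interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The equilibrium states of a system at a given temperature form a Choquet simplex, and these simplices fit together to a bundle over the temperature axis. The question of which bundles occur goes back to Bratteli, Elliott, Herman and Kishimoto, \cite{BEH}, \cite{BEK}. Elliott and Thomsen showed in \cite{ET} that for flows on a simple AF algebra, and in particular on the algebra of a quantum spin system, only the fiber over $0$ is restricted; see \cite{EST} and \cite{ES} for other algebras. Their flows come from classification theory and carry no notion of locality. The systems which motivated the question are given by translation invariant interactions of finite range. Such an interaction is described by finitely many numbers, and the Gibbs phase rule suggests that its phase diagram should be tame. We show here that at low temperature there is no restriction at all. There is a single classical finite range model on $\Z^4$, with finitely many spin values and one external field $\lambda$, such that every proper simplex bundle with non-empty fibers over $[\beta_0,\infty[$ is its bundle of translation invariant KMS states for some value of $\lambda$.

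Earlier flexibility results for translation invariant systems concern either interactions of infinite range, \cite{Is}, \cite{KQW}, \cite{KQ}, \cite{ABR}, or the limit of zero temperature, \cite{GST}, \cite{BCW}. The idea that a Hamiltonian can read the digits of its own parameter is used for quantum ground states in \cite{BCW}. At positive temperature and finite range the closest work is that of Mi\k{e}kisz and Taati, \cite{MT}, who obtain non-periodic Gibbs states on $\Z^4$ from aperiodic tiles. Here we must determine all the invariant Gibbs states.

Several known ideas enter the proof. Simplices are represented by Toeplitz systems as in \cite{Do}, and noisy computations are turned into Gibbs measures as in \cite{GKLM}. The computations are protected by Toom's rule as in \cite{GR}, and by hierarchical redundancy as in \cite{Ci} and \cite{Ga1}. Two further arguments are needed. The first uses mirror symmetry to show that a model built on the tile of Socolar and Taylor, \cite{ST}, has only one equilibrium state at low temperature. The second measures $\beta$ and $\lambda$ to arbitrary precision through a channel whose noise is unknown, by using that two transversal planes in $\Z^4$ meet in a single point.

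\section{Proper simplex bundles}

We use the terminology of \cite{ET}. A \emph{simplex bundle} $(S,\pi)$ is a second countable locally compact Hausdorff space $S$ with a continuous map $\pi:S\to\mathbb R$ whose fibers are compact metrizable Choquet simplices, possibly empty. The continuous real functions on $S$ which are affine on each fiber form the space $\mathcal A(S,\pi)$. The bundle is \emph{proper} if $\pi$ is a proper map and $\mathcal A(S,\pi)$ separates points. An \emph{isomorphism} is a homeomorphism over $\mathbb R$ which is affine on the fibers. By Lemma 4.4 of \cite{ET}, if the bundle is proper and $F\subseteq\mathbb R$ is closed, every continuous fiberwise affine function on $\pi^{-1}(F)$ extends to an element of $\mathcal A(S,\pi)$.

\subsection{Proper simplex bundles from interactions}
Let $\Omega$ be a finite set and $\Phi$ a translation invariant finite range interaction on $\Omega^{\Z^d}$. It generates a flow on the UHF algebra $\bigotimes_{\Z^d}M_{|\Omega|}$. Restriction to the diagonal identifies the $\beta$-KMS states with the Gibbs measures for $\beta\Phi$, by Proposition II.5.4 of \cite{Re}. The translation invariant ones are the \emph{equilibrium states}. They are the invariant measures which maximize entropy minus $\beta$ times energy, and they form a non-empty Choquet simplex $S^\Phi_\beta$; see \cite{Ge} for this and other standard facts about Gibbs measures. For $\beta_0>0$ the set
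$$
\{(\mu,\beta):\ \beta\geq\beta_0,\ \mu\in S^\Phi_\beta\},
$$
with the product topology and the projection to $\beta$, is a proper simplex bundle. We call it the \emph{equilibrium bundle} of $\Phi$ over $[\beta_0,\infty[$.

\section{The main result and applications}

\begin{thm}\label{main}
There are a finite set $\Omega$, a number $\beta_0>0$ and translation invariant interactions $\Phi$ and $\Psi$ on $\Omega^{\Z^4}$, with $\Phi$ of finite range and $\Psi$ a one-site interaction, with the following property. For every proper simplex bundle $(S,\pi)$ with $\pi(S)=[\beta_0,\infty[$ there is $\lambda\in\,]0,1[$ such that the equilibrium bundle of $\Phi+\lambda\Psi$ over $[\beta_0,\infty[$ is isomorphic to $(S,\pi)$.
\end{thm}

By scaling, $\beta_0$ can be any positive number. The hypotheses on $\pi(S)$ cannot be dropped, since equilibrium states always exist and are unique for small $\beta$. The theorem says nothing about the Gibbs states which are not translation invariant, and the proof does not apply in dimensions $2$ and $3$.

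\begin{cor}
The following hold for the interactions $\Phi+\lambda\Psi$.
\begin{itemize}
\item For every non-empty metrizable Choquet simplex $\Delta$ there is a $\lambda$ for which the simplex of equilibrium states is affinely homeomorphic to $\Delta$ for all $\beta\geq\beta_0$.
\item A set $F\subseteq[\beta_0,\infty[$ is, for some $\lambda$, the set of $\beta\geq\beta_0$ with more than one equilibrium state if and only if $F$ is an $F_\sigma$ set.
\item There is a $\lambda$ for which the simplices of equilibrium states at distinct $\beta\geq\beta_0$ are never affinely homeomorphic.
\end{itemize}
\end{cor}
\begin{proof}
For the first item take $S=\Delta\times[\beta_0,\infty[$. For the second, the set of $\beta$ where the fiber has diameter at least $1/n$ is closed, which gives necessity. If $F=\bigcup_nF_n$ with $F_n$ closed, take for $S$ the set of $(t,\beta)\in[0,1]^{\mathbb N}\times[\beta_0,\infty[$ such that $\sum_nt_n\leq1$, and $t_n=0$ when $\beta\notin F_n$. For the third, restrict the KMS bundle of the flow in Theorem 1.1 of \cite{Th} to $[\beta_0,\infty[$.
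\end{proof}

For example, phases can coexist exactly at the rational $\beta\geq\beta_0$, or exactly on a given Cantor set.

\section{Proof of the main result}

In Section \ref{toe} we realize the fibers of $S$ as the invariant measures of $\Z^2$-spaces $Y_\beta$, and encode these spaces in the digits of $\lambda$. In Sections \ref{back}--\ref{inter} we construct the interaction, which does not depend on $S$. It describes a noisy machine with infinitely many levels, placed on a rigid background. High levels measure $\beta$ and $\lambda$ and pass labels down to lower levels. In Sections \ref{faults} and \ref{end} we show that, once the background and the noise are given, the only remaining freedom is a point of $Y_\beta$.

Throughout, $C$ denotes constants independent of $\beta$ and $\lambda$, and $\epsilon$ denotes quantities of the form $Ce^{-\beta/C}$. Both may change from line to line. We take $\beta_0$ so large that all of the finitely many $\epsilon$ which occur are sufficiently small for $\beta\geq\beta_0$. Points of $\Z^4$ are written $(c,p)$ with $c=(x,t)\in\Z^2$ and $p\in\Z^2$. We write $\Z_2$ for the $2$-adic integers. Given $\zeta\in\Z_2^2$, an \emph{$n$-square} is a square in $\Z^2$ of side $2^n$ whose lower left corner $p$ satisfies $p+\zeta\equiv0$ mod $2^n$.

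\subsection{Tools}

A random set $D\subseteq\Z^4$ is \emph{sparse} if $\PP(G\subseteq D)\leq\epsilon^{|G|}$ for all finite $G$. The union of two sparse sets is sparse, whatever their joint law. Given a constant $k$, a non-empty finite set $\Gamma$ is \emph{heavy} if it is connected by steps of length at most $k$ and $|\Gamma\cap D|\geq|\Gamma|/k$. A random set is \emph{scattered} if it is covered by the heavy sets of some sparse set, for some $k$. Finite unions and bounded neighborhoods of scattered sets are scattered. A finite set is \emph{thin} if every ball of radius $m\geq1$ contains at most $Cm$ of its points.

\begin{lemma}\label{sparse} Let $D$ be sparse and $H$ scattered.
\begin{itemize}
\item[(1)] Suppose that to each member $\gamma$ of a disjoint family of finite connected subsets of $D$ we attach at most $C|\gamma|$ points within distance $C|\gamma|$ of $\gamma$. The set of attached points is sparse.
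\item[(2)] $\PP(F\subseteq H)\leq\epsilon^{|F|}$ when $F$ is thin.
\item[(3)] The probability that $H$ contains a path, with steps at most $C$, from a given point to distance $r\geq0$ is at most $\epsilon^{r+1}$.
\end{itemize}
\end{lemma}
\begin{proof}
There are at most $C^m$ connected sets of size $m$ within distance $Cm$ of a given point. Given disjoint sets $\Gamma_i$ are all heavy with probability at most $\prod_i(2\epsilon^{1/k})^{|\Gamma_i|}$. For a finite set $F$, consider the event that there are distinct $v_i\in F$ and disjoint heavy sets $\Gamma_i$ with $\dist(v_i,\Gamma_i)\leq C|\Gamma_i|$ and $\sum_i|\Gamma_i|\geq|F|/C$. Its probability is at most
$$
\epsilon^{|F|/2kC}\Big(1+\sum_{m\geq1}(C\epsilon^{1/2k})^m\Big)^{|F|},
$$
which has the form $\epsilon^{|F|}$. This gives (1).

For (2), choose a heavy set $\Gamma_v\ni v$ for each $v\in F$. By the Vitali lemma there is a disjoint subfamily of the balls $B(v,k|\Gamma_v|)$ whose triples cover $F$. Since $F$ is thin, the event above occurs.

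For (3), apply the Vitali lemma to the points of the path, and select a minimal chain of tripled balls leading from one end to the other. Join the two ends and the consecutive centers by lattice paths, and add the corresponding sets $\Gamma_v$. The result is a connected set through the given point, of size at least $(r+1)/C$, with a proportion at least $1/C$ of its points in the sparse set. Now sum over such sets.
\end{proof}

The next lemma is the combinatorial part of Toom's stability theorem, in the form due to Berman and Simon. It is the Explanation Tree Lemma of \cite{Ga2}, with $x+t$ as time.

\begin{lemma}\label{toom}
Let $D\subseteq\Z^4$. Let $\overline D$ be the smallest set which contains $D$, and which contains $(c,p)$ whenever it contains two of the points $(c',p)$, $(c',p+e_1)$, $(c',p+e_2)$ for $c'=c-e_1$ or for $c'=c-e_2$. Every point of $\overline D$ lies in a set which is heavy for $D$ with $k=4$.
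\end{lemma}

We also use \emph{disagreement percolation}, \cite{vdB}. Suppose that $\mu$ and $\mu'$ satisfy the same finite range DLR equations in a finite set $\Lambda$, and that $f$ depends on the spins in $\Lambda_0\subseteq\Lambda$. Then $|\mu(f)-\mu'(f)|$ is at most $2\|f\|$ times the probability that independent samples differ along a path from $\Lambda_0$ to the complement of $\Lambda$, with steps bounded by the range.

\subsection{Toeplitz systems from proper simplex bundles}\label{toe}

Let $(S,\pi)$ be as in Theorem \ref{main}. Put $\delta_j=10^{-j}$ and $S_j=\pi^{-1}([\beta_0,\beta_0+j+1])$, and choose bounded functions $f_1,f_2,\ldots\in\mathcal A(S,\pi)$ which separate points. We choose recursively finite sets $V_j$ and, for $v\in V_j$, points $s_v\in S_j$, rational numbers $b_v$ with $|b_v-\pi(s_v)|<\delta_j$, and functions $\varphi_v\in\mathcal A(S,\pi)$. Let $F_j$ be the family consisting of $f_1,\dots,f_j$ and the $\varphi_v$ with $v\in V_{j-1}$. We require for all $s\in S_j$ that $(\varphi_v(s))_{v\in V_j}$ is a probability vector, that $\varphi_v(s)=0$ unless $|b_v-\pi(s)|<\delta_j$, and that
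\begin{equation}\label{part}
\sum_{f\in F_j}\Big|f(s)-\sum_{v\in V_j}\varphi_v(s)f(s_v)\Big|<\delta_j/2 .
\end{equation}

On a single fiber this is possible by the theorem of Lazar and Lindenstrauss, \cite{LL}, according to which the continuous affine functions on a metrizable simplex are the closure of an increasing union of spaces spanned by peaked partitions of unity. Extend such a partition to functions in $\mathcal A(S,\pi)$ with sum $1$, and mix in a small multiple of the constant partition to make it strictly positive on the fiber. Since $\pi$ is proper, the requirements then hold on all nearby fibers. A partition of unity in the variable $\beta$ completes the construction.

By rounding, we find stochastic matrices $P_j(w,v)$, $w\in V_{j+1}$, $v\in V_j$, with dyadic rational entries, such that when $s_w\in S_j$,
\begin{gather}
P_j(w,v)>0\ \Rightarrow\ |b_v-b_w|<2\delta_j,\qquad \sum_v|P_j(w,v)-\varphi_v(s_w)|\leq\delta_j,\label{P1}\\
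\sum_{f\in F_j}\Big|f(s_w)-\sum_vP_j(w,v)f(s_v)\Big|\leq\delta_j.\label{P2}
\end{gather}

Next choose $n_1<n_2<\cdots$ with $n_j\geq100j$ and $2^{n_j}\geq|V_j|$, such that $4^{n_{j+1}-n_j}P_j$ has integer entries. Let $R_j$ be a self-delimiting word in the digits $1,2$ which records $n_j$, $n_{j+1}$, $P_j$ and $(b_w)_{w\in V_{j+1}}$, in a format fixed once and for all. Since $n_{j+1}$ takes only $O(\log n_{j+1})$ digits, we can arrange that $R_1\cdots R_j$ has length at most $n_{j+1}/20$. We define
$$
\lambda=0.R_1R_2R_3\cdots\quad\text{in base }4 .
$$
Any number at distance less than $4^{-m}/3$ from $\lambda$ has the same first $m$ digits.

For $w\in V_{j+1}$, the \emph{pattern of $w$} is the labelling of the $n_j$-squares inside an $n_{j+1}$-square which uses the labels $v\in V_j$ in the proportions $P_j(w,v)$, in lexicographic order. A point of $Y$ consists of $\zeta\in\Z_2^2$ and a label from $V_j$ on every $n_j$-square, for all $j$, such that every square of label $w$ carries the pattern of $w$. We omit the null set of $\zeta$ for which the squares containing $0$ do not exhaust $\Z^2$. The group $\Z^2$ acts on $Y$ by translation. Let $W_j$ be the label of the $n_j$-square containing $0$, and put
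$$
Y_\beta=\{y\in Y:\ \lim_jb_{W_j}=\beta\}.
$$
Downward induction in \eqref{P1} shows that on $Y_\beta$,
\begin{equation}\label{near}
|b_{W_j}-\beta|\leq3\delta_j\quad\text{and}\quad s_{W_{j+1}}\in S_j\qquad(j\geq\beta).
\end{equation}

\begin{lemma}\label{simplex}
For each invariant probability measure $m$ on $Y_\beta$ there is a unique $s(m)\in\pi^{-1}(\beta)$ such that
\begin{equation}\label{sm}
\sum_{f\in F_j}\Big|f(s(m))-\int f(s_{W_j})\,dm\Big|\leq2\delta_j\qquad(j\geq\beta).
\end{equation}
The map $m\mapsto s(m)$ is an affine bijection onto $\pi^{-1}(\beta)$.
\end{lemma}
\begin{proof}
Under an invariant measure, the position of $0$ in its $n_j$-square is uniform and independent of $W_j$. So the invariant measures on $Y$ correspond, through the laws $m_j$ of $W_j$, to the sequences of probability vectors with $m_j=m_{j+1}P_j$.

Suppose $m(Y_\beta)=1$. The laws of $s_{W_j}$ have a limit point concentrated on $\pi^{-1}(\beta)$, and its barycenter satisfies \eqref{sm} by \eqref{P2}. By \eqref{P1} and \eqref{sm},
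$$
\sum_v|m_j(v)-\varphi_v(s(m))|\leq\delta_j+2\delta_{j+1}.
$$
Since stochastic matrices contract the $\ell^1$-norm, $s(m)$ determines every $m_j$.

Given $s\in\pi^{-1}(\beta)$, put $q_j=(\varphi_v(s))_{v\in V_j}$. By \eqref{part} and \eqref{P1}, $\|q_j-q_{j+1}P_j\|_1\leq2\delta_j$ for $j\geq\beta$. Hence $m_j=\lim_iq_{i+1}P_i\cdots P_j$ exists and $\|m_j-q_j\|_1\leq3\delta_j$. The corresponding measure $m$ is carried by $Y_\beta$ by the Borel--Cantelli lemma, and $s(m)=s$.
\end{proof}

\subsection{A limit-periodic background}\label{back}

We use an algebraic form of the rules in \cite{ST}. Give $\Z^2$ the geometry of the triangular lattice. Let $E$ be the set of the twelve vectors of length $1$ or $\sqrt3$, and let $\bar v$ be the class of $v$ mod $2$. A \emph{tile} consists of a non-zero class $u$ and non-zero classes $l(e)\neq\bar e$, $e\in E$, such that
$$
l(e)=u\ \text{ if }u\neq\bar e,\qquad l(e)\neq l(-e)\ \text{ if }u=\bar e .
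$$
There are twelve tiles. The isometries of the lattice act on configurations of tiles, and the stabilizer of a site is transitive on the tiles at that site. We impose two constraints, which are invariant under isometries.
\begin{itemize}
\item[(T1)] $l_v(e)\neq l_{v+e}(-e)$.
\item[(T2)] The three values $l_v(e)$, where $v$ is a vertex of a unit triangle and $e$ points from $v$ through its center, are not invariant under the rotations of the triangle.
\end{itemize}
By (T1) each edge $\{v,v+e\}$ has two possible \emph{markings}. They are interchanged by the reflection in the line containing the edge. Along a line of direction $e$, (T1) says that the marking does not change at the sites with $u=\bar e$, and that the values of $u$ at the other sites alternate.

For $\xi\in\Z_2^2$, let $u^\xi(v)$ be the class mod $2$ of $(v+\xi)/2^n$, where $2^n$ is the largest power of $2$ dividing $v+\xi$. Write $\viol(z)$ for the number of constraints violated by a configuration $z$, and $\Lambda_N$ for $\{1,\dots,N\}^2$. We say that $(z,i)$ and $(z',i')$ \emph{match to radius $r$} if the configurations are defined on the discs of radius $r$ about $i$ and $i'$, and an isometry taking $i$ to $i'$ carries one restriction to the other. Part (2) below is a form of Mi\k{e}kisz's strict boundary condition, \cite{Mi}, for patterns taken up to isometry.

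\begin{lemma}\label{tiles}
\begin{itemize}
\item[(1)] For almost every $\xi$ there is a unique configuration $z^\xi$ satisfying the constraints with $u=u^\xi$. Every configuration satisfying the constraints determines a $\xi$, continuously and equivariantly, and it equals $z^\xi$ unless $\xi$ lies in a fixed null set.
\item[(2)] Let $z,z'$ be configurations on $\Lambda_N$ with $\viol(z')=0$. There are random sites $i,i'$, each uniform in $\Lambda_N$, such that for all $r$ the probability that $(z,i)$ and $(z',i')$ do not match to radius $r$ is at most $C(r+1)^2(\viol(z)+N)/N^2$. Likewise, two stationary random configurations on $\Z^2$ with densities of violations $\delta$ and $0$ can be coupled with the bound $C(r+1)^2\delta$ at the origin.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Call the $2$-adic valuation of $\det(e,v+\xi)$ the \emph{order} of the line through $v$ in direction $e$. For almost every $\xi$ all orders are finite. On a line of order $n$, the sites with $u^\xi\neq\bar e$ are those with $v+\xi\equiv0$ mod $2^n$, and their values alternate. This determines markings satisfying (T1), which on that line depend only on $\xi$ mod $2^{n+1}$.

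The determinants of the three lines in (T2) add up to $0$. So two of the lines have the same order and the third has a larger one. The reflection in the third line therefore interchanges the first two marked edges. Invariance under rotation would then make the first marking invariant under the reflection in its own line, which is impossible. Thus (T2) holds.

Conversely, assume (T1). Assign each unit edge $\{v,v+e\}$ to that adjacent unit triangle whose side opposite to $v$ has class $l_v(e)$. By (T1) both ends give the same triangle. Call $v$ a \emph{corner} of a unit triangle if $u(v)$ is the class of the opposite side. Every site is a corner of two triangles, and both edges at a corner are assigned to that triangle. A triangle with two corners thus receives all three edges, and then all its vertices are corners; call it \emph{full}. Without full triangles we would need four edges per site, and there are only three. So every disc of a fixed radius contains a full triangle, with vertices $a,b,c$ say.

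By (T1), $u(v)=u(v+e)$ is possible only when the common value is $\bar e$. Comparing $2a-b$ with $a$ and with $c$ gives $u(2a-b)=u(b)$, and similarly $u(2a-c)=u(c)$. So the point reflection of a full triangle in one of its vertices is full. It follows that $u(v)=\overline{v+\xi}$ whenever $v+\xi\not\equiv0$ mod $2$, where $\xi\equiv a+b+c$. The markings pass unchanged through the midpoints between the sites of the remaining coset, so the tiles on this coset satisfy (T1) after rescaling. Iteration proves (1). The argument is local: if the constraints hold on a disc of radius $C2^k$, there is a unique $\xi$ mod $2^k$ such that $u=u^\xi$ off $L=\{v:v+\xi\equiv0\bmod2^k\}$ on the concentric disc of radius $10\cdot2^k$.

(2) Let $k$ be least with $2^k\geq100(r+1)$, and consider such a disc. Call the lines through $L$ with directions in $E$ \emph{mirrors}. The markings on the mirrors are constant between consecutive points of $L$, and they determine the tiles on $L$. Everything else is determined by $\xi$ mod $2^k$ and is invariant under the reflections in the mirrors.

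Mirrors cross at the points of $L$, at midpoints of edges of $L$, and at centers of triangles of $L$. In each case the group generated by the reflections through the crossing is transitive on the possible markings near it. At a point of $L$ this is the transitivity on tiles. At a midpoint there are two perpendicular mirrors, and each reflection changes only the marking of its own mirror. At a center a group of order six acts freely on the six markings allowed by (T2).

If $i$ is within $2^k/10$ of a crossing, let $G_i$ be the group of this crossing. Otherwise at most one mirror is within distance $r$ of $i$; let $G_i$ be generated by its reflection, or be trivial if there is none. The orbits $G_ii$ partition the sites. By transitivity, the list of isometry classes of the patterns of radius $r$ centered on an orbit depends only on the position of the orbit relative to $L$. Hence, after permuting the sites within each orbit, the class at $i$ is a fixed function of $i+\xi$ mod $2^k$.

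Cut $\Lambda_N$ into squares of side $2^k$. Each square far from the boundary and from the violations then contributes the same list of classes, and the other squares contain at most $C4^k(\viol(z)+N)$ sites. This gives the stated bound for the total variation distance between the two distributions of classes. The partitions into classes refine each other as $r$ grows, so there is a coupling which is maximal for all $r$ at once. For stationary configurations, average the total variation bound and let $N\to\infty$ before coupling.
\end{proof}

Now put a tile $\eta(c,p)$ at each site of $\Z^4$. Let $J-1$ be the number of constraints involving a given site, and consider the Hamiltonian
$$
H_0(\eta)=\sum_p\viol(\eta(\cdot,p))+J\sum_c\sum_{p\sim p'}1[\eta(c,p)\neq\eta(c,p')],
$$
where $p\sim p'$ runs through the edges of the square lattice.

\begin{prop}\label{rigid}
Let $\nu$ be an equilibrium state for $H_0$ at $\beta\geq\beta_0$. There is an equivariant tail measurable function $\xi$ with values in $\Z_2^2$ such that the following holds in almost every extremal component of $\nu$. The set where $\eta(c,p)\neq z^\xi(c)$ is covered by squares $Q_\gamma\supseteq\gamma$ of side at most $C|\gamma|$, each lying in a plane $\{c\}\times\Z^2$, where the $\gamma$ are disjoint connected subsets of a sparse set. In particular this set is scattered. Each digit of $\xi$ is approximated in probability by local functions, uniformly in $\nu$ and $\beta$.
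\end{prop}
\begin{proof}
We consider a family of models in which $c$ ranges over $\Lambda_N$ or $\Z^2$. A pair $p\sim p'$ with different tiles has weight $e^{-\beta J}$, and a violation has weight $e^{-\kappa}$, where $\beta/2\leq\kappa\leq\beta$. Over $\Lambda_N$ we also fix a configuration $z$ and $h\geq0$, and give weight $e^{-h}$ to each site with $\eta(c,p)\neq z(c)$. A \emph{state} is a Gibbs measure which is invariant under the translations in $p$, and also in $c$ when $c$ ranges over $\Z^2$.

\emph{Step 1: Each plane is ordered.} Call a plaquette in a plane $\{c\}\times\Z^2$ \emph{broken} if $\eta$ is not constant on it. Let $c$ range over a box and $p$ over an even torus $T$. The model is reflection positive for reflections of $T$ through lines of sites. If all plaquettes of a plane are broken, it has at least $|T|$ pairs with different tiles. Replacing it by a constant plane, equal to $z(c)$ if $h>0$, multiplies the weight by at least $e^{\beta|T|}$. So $k$ given planes are completely broken with probability at most $\epsilon_0^{k|T|}$, where $\epsilon_0=12e^{-\beta}$. The chessboard estimate, \cite{FILS}, bounds the probability of an intersection of events at distinct plaquettes of $T$ by the product of the $|T|$-th roots of the probabilities that they occur at all plaquettes. Hence the plaquettes of any set $G$ are all broken with probability at most $\epsilon_0^{|G|}$.

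Let $\mu$ be a Gibbs measure. Suppose that a large box $\Lambda$ contains $M$ disjoint translates of $G$, each completely broken with $\mu$-probability at least $a>\epsilon_0^{|G|}$. On $\Lambda$ the density of $\mu$ with respect to the torus measure is at most $e^{o(|\Lambda|)}$. By Jensen's inequality,
$$
e^{saM}\leq e^{o(|\Lambda|)}\big(1+(e^s-1)\epsilon_0^{|G|}\big)^M\qquad(s>0).
$$
A small $s$ gives $M=o(|\Lambda|)$. By invariance, the broken plaquettes are therefore sparse in almost every extremal component of a state.

By the Peierls argument, each plane $\{c\}\times\Z^2$ then carries one tile $z'(c)$ outside squares $Q_\gamma$ surrounding the clusters $\gamma$ of broken plaquettes. We call $z'$ the \emph{profile}. It is tail measurable. With probability tending to $1$ as $r\to\infty$, uniformly in all the parameters, $z'(c)$ is the only tile which occupies a connected set of diameter at least $r$ in $\{c\}\times[-r,r]^2$. So the law of the profile passes to weak limits of states.

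Disagreement percolation and Lemma \ref{sparse}(3) give the following \emph{locality}. Take two of these measures with the same $\kappa$ and $h$ and with given profiles. If, after an isometry, their interactions and their profiles agree within distance $r$ of a site $c$, then their laws at $(c,0)$ differ by at most $\epsilon^{r+1}$. For $r\geq2$ the same holds for the laws within distance $2$ of $(c,0)$.

\emph{Step 2: Pinning preserves the profile.} Work over $\Lambda_N$. Let $z$ be the profile of an ergodic state for $h=0$, and use this $z$ for all $h$. For a state put $w_i=\PP(\eta(i,0)\neq z(i))$. The pressure $P(h)$ per unit area in $p$ is convex, and $-\sum_iw_i$ is a subgradient.

We claim that for every $h$ there is a state with profile $z$. The set of such $h$ is closed and contains $0$. If the claim fails, there is an $h_0$ in this set which is a limit from the right of values with a state of one fixed profile $z'\neq z$. In the limit we obtain a state at $h_0$ with profile $z'$, whose probabilities $w'_i$ satisfy $\sum w'_i\leq\sum w_i$ by convexity. Put $Z=\{i:z'(i)\neq z(i)\}$. On $Z$ we have $w'_i-w_i\geq1-\epsilon$, and elsewhere $|w'_i-w_i|\leq\epsilon^{\dist(i,Z)}$ by locality. So $\sum w_i'>\sum w_i$, a contradiction.

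\emph{Step 3: The profile has few violations.} Let $w_i(h)$ refer to the states of Step 2. Let $w^0_i(h)$ refer to ergodic states of the model pinned to a configuration $z^0$ without violations. Both models have the same pressure at $h=0$. As $h\to\infty$ their pressures tend to $-\kappa\viol(z)$ and $0$. Hence
$$
\kappa\viol(z)=\int_0^\infty\sum_i\big(w_i(h)-w^0_i(h)\big)\,dh .
$$
Couple $i$ and $i'$ by Lemma \ref{tiles}(2), and let $R\geq0$ be the largest integer radius to which $(z,i)$ and $(z^0,i')$ match. Let $Z$ be the set where the profile of the second state differs from $z^0$. If $i'\in Z$, then $w_i-w^0_{i'}\leq-1/2$. Otherwise locality and the bound $w_i\leq e^{C\beta-h}$ give
$$
w_i-w^0_{i'}\leq\min(\epsilon^{R+1},e^{C\beta-h})+\epsilon^{\dist(i',Z)} .
$$
Since $\sum_{i'\notin Z}\epsilon^{\dist(i',Z)}\leq|Z|/2$, the terms involving $Z$ have non-positive total. Thus
\begin{align*}
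\kappa\viol(z)&\leq C(\viol(z)+N)\sum_{r\geq0}(r+2)^2\int_0^\infty\min(\epsilon^{r+1},e^{C\beta-h})\,dh\\
&\leq\epsilon(\viol(z)+N),
\end{align*}
and $\viol(z)\leq N$. Averaging over translations and letting $N\to\infty$, we get for each $\kappa$ a state $\nu_\kappa$ over $\Z^2$ whose profile has no violations.

\emph{Step 4: All equilibrium states.} By convexity of the pressure in $\kappa$, the density of violations of $\eta$ under $\nu_\kappa$, $\kappa<\beta$, is at least that under $\nu$. The same then holds for a limit $\nu'$ of $\nu_\kappa$ as $\kappa\uparrow\beta$, whose profile has no violations.

Let $\delta$ be the density of violations in the profile of $\nu$. Share each constraint equally among its sites, and let $f$ and $f'$ be the expected number of violations of $\eta$ at the origin, given the profile, under $\nu$ and $\nu'$. Couple the profiles by Lemma \ref{tiles}(2). If they match to radius $r\geq2$, then $|f-f'|\leq\epsilon^{r+1}$. In any case $f'\leq\epsilon$, while $f$ is within $\epsilon$ of the number of violations of the profile at the origin. Taking expectations gives
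$$
0\geq\mathbb E(f-f')\geq\delta-\epsilon\delta .
$$
So $\delta=0$, and Lemma \ref{tiles}(1) provides $\xi$. Its law is translation invariant, hence Haar measure, and the profile is $z^\xi$ almost surely.
\end{proof}

The \emph{background} consists of two non-interacting copies of this model, the second with the roles of $c$ and $p$ exchanged. Let $\xi$ and $\zeta$ be their parameters. In any equilibrium state $(\xi,\zeta)$ is Haar distributed. By disagreement percolation, two Gibbs measures with scattered deviations from the same $(z^\xi,z^\zeta)$ are equal. So the background has a unique equilibrium state $\nu_\beta$, and its tail field is generated by $(\xi,\zeta)$.

\subsection{A self-simulating machine}\label{mach}

Fix typical $\xi$ and $\zeta$. A \emph{field} is a function of $p\in\Z^2$ with values in $\Sigma=\{\pm1\}^s$, where $s$ is chosen below. The first coordinate of a symbol is its \emph{sign}, and majorities are taken coordinatewise. We first describe two tasks, to be performed on each $n$-square of $\zeta$ when the corners of these squares are marked.

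\emph{Task 1} is to mark the corners of the $(n+1)$-squares, using $u^\zeta$. This is possible because, for a marked $p$, three of the four classes $u^\zeta(p+2^na)-\bar a$, $a\in\{0,1\}^2$, equal the class of $(p+\zeta)/2^n$.

\emph{Task 2} receives a field of signs, the \emph{message}, and eight fields of signs, the \emph{samples}, indexed by $(i,k)\in\{0,1,2,3\}\times\{1,2\}$. Let $M_i$ be the mean of the product of the samples $(i,1)$ and $(i,2)$ over $2^{\lfloor n/2\rfloor}$ equally spaced points in the bottom row of the square. Solve
\begin{equation}\label{est}
\frac{M_1-M_0}{M_2-M_0}=\frac{1+\tanh^2\hat\beta}{2},\qquad\frac{M_3-M_0}{M_1-M_0}=\frac{\tanh\hat\beta\hat\lambda}{\tanh\hat\beta}
\end{equation}
for $\hat\beta>0$ and $\hat\lambda$, to $n$ binary places. Decode the first $\lfloor n/20\rfloor$ digits of $\hat\lambda$ as records $R_1,R_2,\dots$. If there is a complete record $R_j$ with $n_{j+1}=n$, do the following.
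\begin{itemize}
\item Read a label $w\in V_{j+1}$ from the message. Labels are written in the bottom row of their square, and every row is read as some label.
\item If $|b_w-\hat\beta|>\delta_j$, replace $w$ by a label with $b_w$ closest to $\hat\beta$.
\item Overwrite the message by the pattern of $w$.
\end{itemize}
In all other cases, including those where the data make no sense, leave the message unchanged.

A Turing machine can perform these tasks in time polynomial in $2^n$, with working space polynomial in $n$. We run one such machine in each square, starting from its corner. This gives an integer $K$ and two cellular automata of range $1$, the first with access to $u^\zeta$, which for every $n$ complete the tasks within $K^{n+1}$ steps and then stand still. They do not depend on $(S,\pi)$ or on any of the choices below.

\smallskip
\emph{Cells and steps.} Let $q\leq U$ be powers of $2$. A \emph{cell of level $n$} is an interval of $q^n$ integers whose first point $x$ has $x+\xi_1\equiv0$ mod $q^n$. A \emph{step of level $n$} is an interval of $U^n$ times, defined in the same way from $\xi_2$. The $q$ cells of level $n$ in a cell of level $n+1$ form a \emph{colony}, and have \emph{addresses} $0,\dots,q-1$.

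We single out an address $o$ and one hundred addresses of each of five \emph{colors}. These are the \emph{special} addresses. We fix $q$ so large that they can be placed more than $2000$ apart from each other and from the ends of the colony. The \emph{center} of a cell is the integer reached by passing repeatedly to the subcell of address $o$.

One address of each color is a \emph{hole}. A cell carries a \emph{tag} in $\{0,\dots,q-1\}$. The tag is its address, except at a hole, where it is the tag of the cell of the next level. The address of a cell is determined, by majority, from its own tag and those of its two neighbors. We choose $\Sigma$ large enough to contain the tags and the alphabets of the two automata, and extend the automata to $\Sigma$ arbitrarily.

A cell has a \emph{main bank} and eight \emph{source banks} $(i,k)$. A bank has five registers, each holding a field: a store, a bus, two work registers and a message register. Consider a cell with center $x$ at the beginning $t$ of a step. The value at $p$ of one of its registers is said to be \emph{located} at the site
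\begin{equation}\label{loc}
(x,t,p),\qquad(x,t,p+(0,t)),\qquad(x,t,p+(x,2t)),
\end{equation}
for the main bank, the banks $(i,1)$ and the banks $(i,2)$, respectively.

\smallskip
\emph{Instructions.} In one step of level $n$, all cells of level $n$ execute the same instruction. Registers which are not mentioned are unchanged.
\begin{itemize}
\item An \emph{ordinary} instruction replaces the values at $p$ in a bank by a function of the tags of the cell and its two neighbors, and of the values at $p$ in the same bank of these three cells. There is one arbitrary function for the main bank and one common to all source banks.
\item $\ins{Shift}^\pm$, $\ins{Run}_1$, $\ins{Run}_2$ and $\ins{Grid}$ act on the first main work register. The first translates the field by $\pm q^ne_1$. The next two apply $K^n$ steps of the respective automaton. The last writes the field which marks the corners of the $n$-squares.
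\item $\ins{Read}_k$, $k=1,2$, writes in the first main work register the signs of the stores of the four banks $(i,k)$, using the values located at the same site.
\item $\ins{Coin}$ gives new values to the stores of the source banks, in the cells of address $o$. For $n\geq1$ any new values are allowed. For $n=0$ they are specified in Section \ref{inter}.
\end{itemize}
The ordinary instruction $\ins{Idle}$ erases everything except the main message register and the stores at special addresses. The set of instructions is finite and does not depend on $U$.

\smallskip
\emph{Simulation.} Each register of level $n+1$ is represented in its colony by five \emph{copies}. They are kept in the stores of the same bank, at one address of each color. All source banks use the same addresses, and the main bank uses other ones. We \emph{define} the register of level $n+1$, at the beginning of a step of that level, to be the majority of its copies.

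We now assign to each instruction a word of $U$ instructions, the same for all $n$. Ordinary instructions can \emph{fetch} a store or a tag from a given address in the same or an adjacent colony: load it on the otherwise empty bus, move the bus, and unload it. They can also evaluate any function of fetched symbols, by running through its table with one work register as a flag and the other for the result. The word has three parts.

The \emph{simulation part} has ten rounds, separated from each other and from the rest by $2000$ instructions $\ins{Idle}$. In the first five rounds, one for each color, the colony fetches the copies and the tags at the holes of the three adjacent colonies, takes majorities, and computes the new registers of level $n+1$. It writes only in spare stores of that color. In the last five rounds, one for each color, the results replace the old copies.

To compute $\ins{Shift}^\pm$ we use the same instruction $q$ times. For $\ins{Run}_k$ we use it $K$ times. For $\ins{Grid}$ we use $\ins{Grid}$ followed by Task 1, that is, $K$ times $\ins{Run}_1$. Symbols are renamed by ordinary instructions as needed.

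The word of $\ins{Coin}$ has $\ins{Coin}$ as its \emph{first} letter, and the rounds take the new values from address $o$. The word of $\ins{Read}_k$ has $\ins{Read}_k$ as its first letter. Its second letter saves the results in the main stores at the five addresses which hold the copies of the source stores. The rounds fetch these five fields and take their majority. For $k=2$ they first use $\ins{Shift}^\pm$ to undo the displacement $(a-o)q^ne_1$ which \eqref{loc} causes at address $a$.

The \emph{production part} is the same for all words and has the same position in them. It does not alter the copies. At address $o$ it executes $\ins{Coin}$, then $\ins{Read}_2$ two steps later, and $\ins{Read}_1$ another two steps later, saving the results as samples. It fetches a copy of the main message register of level $n+1$ and performs Task 2, by $\ins{Grid}$ and $K$ times $\ins{Run}_2$. It spreads the result over the colony on the main bus. Then one instruction \emph{writes} it in all main message registers of level $n$. No other instruction of the word changes these registers.

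The \emph{final part} erases the stores which are not copies and ends with at least $2000$ instructions $\ins{Idle}$. We choose $U$ large enough for all words and pad them to length $U$.

The instructions of level $n$ during a step of level $n+1$ are required to spell the word of the instruction of that step. All words end in $\ins{Idle}$, and most tags do not depend on the next level. So all instructions and all tags are uniquely determined for almost every $\xi$.

\subsection{The interaction}\label{inter}

Let $\theta(c)$, $c=(x,t)$, be the pair consisting of the tag at $x$ and the instruction at $t$, both of level $0$. It can be computed from the background.

\begin{lemma}\label{control}
There is a function $F$ with the following property. For almost every $\xi$, the equation $g(c)=F(z^\xi(c),g(c-e_1),g(c-e_2))$ has a solution $g^\xi$, with values in strings of signs of a fixed length, such that $g^\xi(c)$ contains $\theta(c)$. Moreover, each coordinate of each $g^\xi(c)$ has a finite rank, and its value is forced by $z^\xi(c)$ and the correct values of those coordinates at $c-e_1$ and $c-e_2$ which have smaller rank.
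\end{lemma}
\begin{proof}
Regard $\theta$ as a function of $\chi=c+\xi$. Each of its two components at $\chi$ is a function of $\chi$ mod $2^k$ and of the same component at $\lfloor\chi/2^k\rfloor$, with $2^k=q$ or $U$. For some residues it does not depend on the latter.

To an $(n+1)$-square of $\xi$ with corner $c$ we attach $\chi=(c+\xi)/2^{n+1}$ and the \emph{relay} $c-2^n(1,1)$. The relays are the sites with $u=(1,1)$. Those of the $(n+1)$-squares lie on the rows and columns of order $n$. Let signals travel east along rows and north along columns, and be rewritten only at relays. Then each relay hears from its western and southern neighbors for the same $n$.

Halfway to the southern neighbor there is a site with $u=(1,0)$. Let this site send north, on a separate track, its value $l(e_1)$ and the signal of its row. The values $l(e_1)$ received in this way by a relay and its two western neighbors alternate if and only if that row has order $n+1$, that is, if and only if $\chi_2$ is even. In this case the signal of the row comes from the relay of the enclosing $(n+2)$-square. If $\chi_2$ is odd, the southern neighbor has the same enclosing square and passes this signal on. The parity of $\chi_1$ is found symmetrically.

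So each relay knows $\chi$ mod $2$ and hears from the relay of $\lfloor\chi/2\rfloor$. Let it hold the parities and the values of $\theta$ at $\lfloor\chi/2^i\rfloor$ for $0\leq i\leq\log_2U$. It computes these from what it hears. Finally, the relay of a $1$-square informs the four sites of that square through finitely many more tracks. For almost every $\xi$ the residues mentioned above occur at arbitrarily high digits in every relevant progression of digits. So the recursion for each coordinate terminates.
\end{proof}

The spin at a site of $\Z^4$ consists of the two background tiles, a \emph{control} string $g$, eight signs $\sigma_{i,k}$ called \emph{sources}, and the values of the registers of level $0$ located at the site. This defines $\Omega$.

The \emph{prescribed value} of $g(c,p)$ is $F(\eta(c,p),g',g'')$. Here $\eta$ is the first background, and $g'$ and $g''$ are the majorities of $g$ over $p,p+e_1,p+e_2$ at $c-e_1$ and $c-e_2$. The prescribed value of a bank at $(x,t+1,p)$ is the result of an instruction of level $0$. The instruction and the tags are taken from the control strings at $(x,t,p)$ and $(x\pm1,t,p)$, and $u^\zeta$ is taken from the second background. The instruction $\ins{Coin}$ replaces a value in the store of bank $(i,k)$ by the source $\sigma_{i,k}$ at the site where that value was located. Since the displacements in \eqref{loc} are linear, these rules are translation invariant and of finite range.

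The \emph{innovation} of the control string, or of a bank, is the coordinatewise product of its actual and prescribed values. The Hamiltonian $\Phi+\lambda\Psi$ is the sum of the two background Hamiltonians, the number of non-trivial innovations, and the one-site terms
$$
-\sum_{i=0}^3a_i\sigma_{i,1}\sigma_{i,2},\qquad(a_0,a_1,a_2,a_3)=(0,1,2,\lambda).
$$

Let $\Theta$ map a configuration to its \emph{environment} $\omega$, which consists of the background, the sources and the innovations. The elements of $\Theta^{-1}(\omega)$ are the \emph{trajectories} over $\omega$. The Hamiltonian is a function of $\omega$, in which the sources and the innovations enter only through one-site terms. As such it has a unique equilibrium state $\PP_\beta$, the product of $\nu_\beta$ with an i.i.d.\ measure.

The equations for a trajectory can be solved recursively in any box, first in $x+t$ for $g$ and then in $t$ for the banks. So $\Theta$ is onto and every invariant measure has an invariant lift. For the same reason a trajectory is determined in a box by $\omega$ and its values near the boundary, so $\Theta$ preserves entropy. By the variational principle,
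\begin{equation}\label{lift}
S^{\Phi+\lambda\Psi}_\beta=\{\mu\text{ translation invariant}:\ \Theta_*\mu=\PP_\beta\}.
\end{equation}

\subsection{Faults and samples}\label{faults}

The estimates in this section refer to $\PP_\beta$ conditioned on $(\xi,\zeta)$.

\begin{lemma}\label{gsc}
Almost surely the control strings are determined by the background and their own innovations. The set where $g(c,p)\neq g^\xi(c)$ is scattered.
\end{lemma}
\begin{proof}
Let $Q_\gamma$ be one of the squares of Proposition \ref{rigid} for the first background, of side $m$, in the plane over $c$. Attach to $\gamma$ the top and right sides of the same square in the plane over $c-2me_1$, and its top right corner in the planes over $c-je_1$, $0\leq j\leq2m$. Under the rule of Lemma \ref{toom} the two sides persist, and they fill the square in $2m$ steps.

Let $D$ consist of all attached points and the non-trivial innovations of $g$. It is sparse by Lemma \ref{sparse}(1), and $\overline D$ contains all sites where the first background is wrong. By induction on the rank in Lemma \ref{control}, $\overline D$ contains all sites where $g$ is wrong. It is scattered by Lemma \ref{toom}. Two different solutions would differ along an infinite backward path in $\overline D$, which Lemma \ref{sparse}(3) excludes.
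\end{proof}

A trajectory determines the registers of all levels by taking majorities. A \emph{fault of level $n$} is the location of a value which does not follow from the preceding registers of level $n$ by the true instruction of that level. There is a scattered set $B_0$, depending only on $\omega$, which contains all faults of level $0$. Indeed, take a bounded neighborhood of the non-trivial innovations, the wrong control strings and the wrong tiles. Let $d_n$ be the metric given by
$$
\max\big(|x|/q^n,\ |t|/U^n,\ \|p\|_\infty/U^n\big).
$$
Define $B_{n+1}$ to be the set of sites $v$ such that the part of $B_n$ within $d_{n+1}$-distance $100$ of $v$ has $d_n$-diameter greater than $1000$.

\begin{lemma}\label{ft}
\begin{itemize}
\item[(1)] In every trajectory, all faults of level $n$ lie in $B_n$.
\item[(2)] For each site $v$ there are at most $C^{2^n}$ thin sets, each of $2^n$ points within $d_n$-distance $200$ of $v$, such that $v\in B_n$ only if $B_0$ contains one of them. In particular $\PP(v\in B_n)\leq\epsilon^{2^n}$.
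\end{itemize}
\end{lemma}
\begin{proof}
(1) An instruction of level $n$ moves information by at most $3U^n$ in the last two coordinates. During a word, a colony depends only on the adjacent colonies. So a value of level $n+1$ located at $v$ is affected, during the last two steps of level $n+1$, only by faults of level $n$ within $d_{n+1}$-distance $10$ of $v$. Suppose $v\notin B_{n+1}$. By induction these faults have $d_n$-diameter at most $1000$. They therefore meet at most one round and at most one special address.

If they miss the simulation part of the last step, all five rounds compute the correct result from the majorities, and at most one copy is damaged afterwards. Otherwise they miss the simulation part of the step before. That part therefore left five equal copies of each register. The faults can then spoil only the color of the round and the color of the address which they meet. Damage at $o$ affects only the values which $\ins{Coin}$ leaves free. So at least three of the final copies are correct.

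(2) If $v\in B_n$, choose two points of $B_{n-1}$ which witness this, and continue down to $B_0$. The descendants of a point of $B_m$ are within $d_m$-distance $200$ of it. So two of the final points whose lines separate at $B_{m+1}$ have ordinary distance at least $q^m$. The $2^n$ final points are thus distinct and form a thin set. The number of choices is at most $\prod_{m=1}^n(CU^m)^{8\cdot2^{n-m}}\leq C^{2^n}$. Apply Lemma \ref{sparse}(2).
\end{proof}

By (2) and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{far}
d_{n+1}(0,B_n)\to\infty .
\end{equation}
The proof of (1) also applies, for $n\leq N$, if the main bank is started at the beginning of a step of level $N$ from a state where all five copies agree at all levels below $N$.

The next lemma shows that the machine remembers nothing except its messages.

\begin{lemma}\label{forget}
For almost every $\omega$, all trajectories over $\omega$ have the same source banks. Two of them are equal if, for all large $n$, their main message registers of level $n$ agree within $d_n$-distance $200$ of the origin.
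\end{lemma}
\begin{proof}
Take two trajectories. We argue first for the source banks alone, and then for all banks, knowing that the source banks agree. Let $\Delta_n$ be the set of locations where the registers of level $n$ under consideration differ.

The \emph{side margin} consists of the cells within $1000$ addresses of the end of a colony. The \emph{final margin} consists of the last $1000$ steps of a word. If there are no faults of level $n$ within $d_{n+1}$-distance $10$, a value of a source bank in either margin is determined by the registers of level $n+1$ within that distance. Indeed, only the copies survive in the final margin, and only fetched copies and tags enter the side margin. Under the same condition, the main bank of level $n$ is determined by the registers of level $n+1$ and the source banks.

We claim that every $v\in\Delta_0$ is within $d_n$-distance $100$ of $\Delta_n\cup B_n$. Assume this for $n$, and let $v\in\Delta_0\setminus B_{n+1}$. Since the innovations agree, there is an infinite backward path in $\Delta_0$ from $v$. The part of $B_n$ within $d_{n+1}$-distance $100$ of $v$ has $d_{n+1}$-diameter less than $1$. So the path has a point within $d_{n+1}$-distance $50$ of $v$ and at $d_{n+1}$-distance more than $20$ from $B_n$. Within a further $d_{n+1}$-distance $3$, the path reaches the end of a colony or the middle of a final margin. By induction there is a point of $\Delta_n$ in that margin, within $d_n$-distance $100$. By the preceding paragraph it is within $d_{n+1}$-distance $10$ of $\Delta_{n+1}$. This proves the claim.

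For almost every $\xi$ there are infinitely many $n$ for which the $d_n$-ball of radius $200$ about the origin lies in both margins. In the absence of faults, all registers there are empty except the main message register. The lemma now follows from the claim and \eqref{far}.
\end{proof}

A \emph{node of level $n$} consists of a cell and a step of level $n+1$, together with an $n$-square. Its \emph{samples} are the signs which its production part is instructed to read from the source banks of level $n$. By Lemma \ref{forget} they are functions of $\omega$. So are its estimates $\hat\beta$ and $\hat\lambda$.

\begin{lemma}\label{therm}
With probability at least $1-C2^{-n/4}$, the samples of a given node of level $n$ satisfy
$$
|M_i-A-B\tanh(\beta a_i)|\leq2^{-n/8},\qquad i=0,1,2,3,
$$
for some numbers $A$ and $B\geq1/2$ which do not depend on $i$. On this event, for large $n$, $|\hat\beta-\beta|+|\hat\lambda-\lambda|=O(2^{-n/8})$, uniformly for $\beta$ in bounded sets.
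\end{lemma}
\begin{proof}
Condition on the $\sigma$-field $\mathcal G$ generated by the background and the control strings. No instruction, right or wrong, lets a value at $p$ in a source bank depend on another bank or on another $p$. By \eqref{loc}, each source bank thus splits into autonomous systems on parallel planes. By Lemma \ref{forget}, each system is a function of the sources and innovations in its plane. The function is the same for all $i$. A plane of a bank $(i,1)$ meets a plane of the bank $(i,2)$ in exactly one site.

Let $X_p$ and $X'_p$ be the samples $(i,1)$ and $(i,2)$ at $p$. Let $v(p,p')$ be the common site of the planes of $X_p$ and $X'_{p'}$. Let $x$ be the center of the cell of the node, and $t$ the time of its $\ins{Coin}$. By \eqref{loc} and the timing of the two readings,
$$
v_p:=v(p,p)=(x,t,p-(0,4U^n)).
$$
Write $\mathbb E(X_p\mid\sigma_{i,1}(v_p))=\alpha_p+\gamma_p\sigma_{i,1}(v_p)$, and define $\alpha'_p,\gamma_p'$ in the same way from $X'_p$ and $\sigma_{i,2}(v_p)$. Each source by itself is a fair sign, so these coefficients do not depend on $i$. Given the two sources at $v_p$, the two samples are independent. Hence
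$$
\mathbb E(X_pX'_p)=\alpha_p\alpha'_p+\gamma_p\gamma'_p\tanh(\beta a_i).
$$
Let $A$ and $B$ be the means of $\alpha_p\alpha'_p$ and $\gamma_p\gamma_p'$ over the $N=2^{\lfloor n/2\rfloor}$ sample points.

For $p\neq p'$, the products at $p$ and $p'$ are independent given the sources at $v(p,p')$ and $v(p',p)$. Let $\rho(p,p')$ be the variance of the conditional expectation of $X_pX_p'$ given these sources. The covariance of the two products is at most $(\rho(p,p')+\rho(p',p))/2$. For fixed $p$ these pairs of sites are disjoint, so $\sum_{p'}\rho(p,p')\leq1$ by Bessel's inequality. Thus $M_i$ has variance at most $2/N$, and Chebyshev's inequality gives the displayed estimate of the lemma.

It remains to bound $B$, and we no longer condition on $\mathcal G$. Call $p$ \emph{bad} if $B_m$ comes within $d_{m+1}$-distance $10$ of $v_p$ for some $m\leq n$. The word of $\ins{Coin}$ begins with $\ins{Coin}$, which acts at address $o$. So if $p$ is not bad, the sources at $v_p$ are passed up through all levels and equal the samples. It follows that $\gamma_p\gamma_p'\geq1-4\PP(p\text{ is bad}\mid\mathcal G)$.

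By Lemma \ref{ft}(2), the probability that some sample point is bad with $m>\sqrt n$ is at most $C2^{-n}$. For $m\leq\sqrt n$ and large $n$, the thin sets of Lemma \ref{ft}(2) are much smaller than the spacing of the sample points. A union of such sets, at most one for each point, is therefore thin. By Lemma \ref{sparse}(2), any $k$ given points are all bad in this way with probability at most $(\sum_m(C\epsilon)^{2^m})^k$. Hence more than $N/20$ points are bad with probability at most $C2^{-n}$. By Markov's inequality, $B\geq1-4/10$ outside an event of probability $C2^{-n}$.

The last assertion follows from \eqref{est}, because $\tanh\beta/\tanh2\beta=(1+\tanh^2\beta)/2$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{main}}\label{end}

Let $\lambda$ and $Y_\beta$ be obtained from $(S,\pi)$ as in Section \ref{toe}. We let $\Z^4$ act on $Y_\beta$ through its last two coordinates.

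The \emph{input} of a node of level $n$ is the main message of level $n+1$ in its cell at the end of its step, restricted to its square. Its \emph{output} is the result of Task 2 on its input and its samples. Its \emph{parent} is the node of level $n+1$ whose writing instruction was the last to act on that input. The node is \emph{clean} if $B_n$ does not come within $d_{n+1}$-distance $20$ of it. By Lemma \ref{ft}, the output of a clean node is written in the message registers of level $n$ and stays there until the next writing. It therefore supplies the inputs of the children of the node.

Each site has a \emph{line of ancestors}, beginning with the node of level $0$ which contains it. Its ancestor of level $n$ is within $d_{n+1}$-distance $3$ of the site. For almost every $(\xi,\zeta)$, any two lines merge. Indeed, the squares containing $0$ exhaust $\Z^2$, and at infinitely many levels the origin lies in the middle of a colony and of a final margin.

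\begin{lemma}\label{bij}
For $\PP_\beta$-almost every $\omega$ there is a bijection from the trajectories over $\omega$ onto the points of $Y_\beta$ over $\zeta$. It is Borel in the trajectory and commutes with translations.
\end{lemma}
\begin{proof}
Let $E_i$ be the event that all ancestors of the origin of level $n\geq n_i$ are clean, find the first $\lfloor n/20\rfloor$ digits of $\lambda$ correctly, and satisfy $|\hat\beta-\beta|\leq\delta_j$ when $n=n_j$. By Lemmas \ref{ft} and \ref{therm}, and since $n_j\geq100j$, we have $\PP_\beta(E_i)\to1$, uniformly for $\beta$ in bounded sets. Assume that $E_i$ occurs for some $i>\beta+1$.

Given a trajectory, let $w_j$ be the label in the input of the ancestor of level $n_j$. The ancestors at the other levels pass on their input unchanged. Let $j\geq i$, and let $w$ be the label whose pattern is written at level $n_{j+1}$. Since $\pi^{-1}(\beta)\neq\emptyset$, some label in $V_{j+1}$ has $b$-value within $\delta_{j+1}$ of $\beta$. So $|b_w-\beta|\leq\delta_j+\delta_{j+1}$, whether or not a replacement was made. By \eqref{P1}, $|b_{w_j}-\beta|\leq4\delta_j$. As $5\delta_j<\delta_{j-1}$, no replacement is made at level $n_j$. This holds for all $j\geq i$. So there is a unique $y\in Y_\beta$ over $\zeta$ with
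\begin{equation}\label{Ww}
W_j(y)=w_j\qquad(j\geq i).
\end{equation}
Since lines of ancestors merge, the map to $y$ commutes with translations.

Suppose that two trajectories give the same $y$. The ancestors of the origin then have the same outputs at arbitrarily high levels. By \eqref{far}, for large $n$ all nodes of level $n$ within $d_{n+1}$-distance $10$ of the origin are clean, and so are all their ancestors. Their lines merge with that of the origin, and the samples depend only on $\omega$. So these nodes have the same outputs in the two trajectories. By Lemma \ref{forget} the trajectories are equal.

Finally, let $y\in Y_\beta$ lie over $\zeta$. Take a large $N$ such that the step of level $N$ containing the origin is in the middle of a final margin, and let $n_j<N\leq n_{j+1}$. Keep the control strings and source banks determined by $\omega$. Start the main bank one hundred steps of level $N$ before the origin. Use a state in which all copies agree below level $N$, and in which every message register of level $N$ holds the labels of $y$ on the $n_j$-squares. These registers supply the input of the ancestor of level $N-1$. By \eqref{near} no replacements are made, so $w_k=W_k(y)$ for $i\leq k\leq j$. A limit point as $N\to\infty$ is a trajectory which gives $y$.
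\end{proof}

By \eqref{lift} and Lemma \ref{bij}, the equilibrium states correspond affinely to the invariant laws of pairs $(\omega,y)$, where $\omega$ has law $\PP_\beta$ and $y\in Y_\beta$ has the same $\zeta$. The translations in $c$ fix $y$. An event of $\omega$ which is invariant under them is a tail event up to a null set. It is therefore a function of $(\xi,\zeta)$, and hence of $\zeta$. By the mean ergodic theorem for these translations, $\omega$ and $y$ are independent given $\zeta$. Conversely, every invariant measure on $Y_\beta$ has such a relative product with $\PP_\beta$. So the equilibrium states correspond affinely and bijectively to the invariant measures on $Y_\beta$. With Lemma \ref{simplex} we obtain a bijection
$$
(\mu,\beta)\mapsto s(\mu,\beta)\in\pi^{-1}(\beta)
$$
from the equilibrium bundle onto $S$, which is affine on the fibers.

It remains to prove continuity. By \eqref{sm} and \eqref{Ww},
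$$
f_k(s(\mu,\beta))=\lim_{j\to\infty}\int f_k(s_{w_j})\,d\mu ,
$$
uniformly for $\beta$ in bounded sets. The label $w_j$ depends on finitely many spins and finitely many digits of $\xi$ and $\zeta$. By the last assertion of Proposition \ref{rigid}, each integral is a continuous function of $(\mu,\beta)$. Since the $f_k$ separate points and $\pi$ is proper, $s$ is continuous. A continuous bijection which intertwines two proper maps to $\mathbb R$ is a homeomorphism. This proves Theorem \ref{main}. \qed

\end{document}
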